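\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{geometry}

\title{Constant mean curvature surfaces and\\ hyperkähler structures on quasi-Fuchsian space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CPS}{\mathcal{CP}(S)}
\newcommand{\TS}{\mathcal{T}(S)}
\newcommand{\FS}{\mathcal{F}(S)}
\newcommand{\QFS}{\mathcal{QF}(S)}
\newcommand{\AFS}{\mathcal{AF}(S)}
\newcommand{\XS}{\mathcal{X}(S)}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hs}{\mathcal{H}^{\mathrm{st}}}
\newcommand{\can}{\omega_{\mathrm{can}}}
\newcommand{\hol}{\mathit{hol}}
\newcommand{\I}{\mathit{I}}
\newcommand{\II}{\mathit{I\!I}}
\newcommand{\PSL}{\mathit{PSL}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bI}{\mathbf{I}}
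\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bK}{\mathbf{K}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{introA}{Theorem \ref{main}}
\newtheorem*{introB}{Theorem \ref{noext}}
\newtheorem*{introC}{Theorem \ref{image}}

\begin{document}

\maketitle

We prove that the entire quasi-Fuchsian space of a closed surface carries hyperkähler structures which are invariant under the mapping class group and compatible with its complex structure and with Goldman's symplectic form. Donaldson had found such a structure on the open subset of almost-Fuchsian manifolds; we prove that his structure does not extend. The new metrics are obtained by replacing minimal surfaces with surfaces of constant mean curvature close to $1$. Their Kähler forms are given explicitly by the area of this surface and the renormalized volume between the surface and the ideal boundary.

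\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix a closed oriented surface $S$ whose genus $g$ is at least $2$. Three deformation spaces attached to $S$, each of real dimension $12g-12$, appear in this paper.

\begin{itemize}
\item The space $\CPS$ of complex projective structures is a complex manifold, with a holomorphic projection $p$ onto Teichmüller space $\TS$. It carries Goldman's complex symplectic form $\omega_G$ \cite{Gol84}.
\item Quasi-Fuchsian space $\QFS$ is an open subset of $\CPS$. It contains the Fuchsian locus $\FS\approx\TS$, on which $\omega_G$ is the Kähler form $\omega_{WP}$ of the Weil-Petersson metric $g_{WP}$.
\item Taubes' space $\cH$ \cite{Tau04} parametrizes equivariant minimal immersions of the universal cover $\tilde S$ in $\HH^3$. The conformal class and the Hopf differential of the immersion define a map $\Psi:\cH\to T^*\TS$.
\end{itemize}

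Uhlenbeck's almost-Fuchsian space $\AFS$ \cite{Uhl83} is an open subset of all three. Using a renormalized volume, Loustau \cite{Lou15b} proved that on $\AFS$
\begin{equation}\label{loustau}
\re\Psi^*\can=-\im\omega_G~,
\end{equation}
where $\can$ is the canonical symplectic form of $T^*\TS$. This identity reflects a hyperkähler structure on $\AFS$, discovered by Donaldson \cite{Don03} and studied by Hodge \cite{Hod05} and Trautwein \cite{Tra18}.

Let us call a hyperkähler structure on an open subset of $\CPS$ \emph{compatible} if its three Kähler forms are $(\kappa,\re\omega_G,\im\omega_G)$ for some $\kappa$.\footnote{A complex symplectic form determines its complex structure. Hence $\kappa$ is then a Ricci-flat Kähler form for the usual complex structure of $\CPS$.} Donaldson's structure is compatible, and it is invariant under the mapping class group. However, $\AFS$ is only a neighborhood of the Fuchsian locus, and the construction relies on the uniqueness of the minimal surface, which fails in $\QFS$ \cite{And83}. Hitchin's metrics \cite{Hit87} are compatible and defined on all of $\QFS$, but they depend on the choice of a complex structure on $S$ and are not invariant. The natural question is whether $\QFS$ itself has an invariant compatible hyperkähler structure. We show that it does.

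For $H$ close to $1$, every quasi-Fuchsian manifold contains a distinguished immersed surface $\Sigma_H$ of constant mean curvature $H$.\footnote{Mean curvature is the average of the principal curvatures, so that horospheres have $H=1$.} Let $A_H$ be its area, and let $W_H$ be the renormalized volume between $\Sigma_H$ and the upper ideal boundary.

\begin{introA}
There is a constant $H_*<1$, independent of $g$, such that for every $H\in[H_*,1)$ the form
\begin{equation}
\kappa_H=\frac{1}{\sqrt{1-H^2}}\Big(H\,p^*\omega_{WP}-i\partial\bar\partial\big(A_H+2H\,W_H\big)\Big)
\end{equation}
is defined on the whole of $\QFS$, and $(\kappa_H,\re\omega_G,\im\omega_G)$ is a hyperkähler structure invariant under the mapping class group. The Fuchsian locus is totally geodesic, with induced metric $(1-H^2)^{-1/2}g_{WP}$.
\end{introA}

Near $\FS$, the form $\kappa_H$ is defined for every $H$, and $H=0$ gives Donaldson's structure. Our second result shows that one has to move away from $H=0$.

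\begin{introB}
There is $\varepsilon=\varepsilon(S)>0$ such that for $0\leqslant H<\varepsilon$, no Ricci-flat Kähler form on $\QFS$ agrees with $\kappa_H$ near $\FS$. In particular, Donaldson's structure does not extend to a compatible hyperkähler structure on $\QFS$.
\end{introB}

Here is the idea of the construction. Rather than extending the metric from $\AFS$ to $\QFS$, we embed $\QFS$ into $\AFS$. Lawson's correspondence \cite{Law70} turns an almost-Fuchsian minimal surface into an equivariant surface of constant mean curvature $H$, with a different holonomy. The hyperbolic Gauss map of the new surface is a projective structure, so we get a map $Z_H:\AFS\to\CPS$. This map is holomorphic and symplectic for a complex structure of Donaldson's metric which depends on $H$. Moreover, its image becomes very large as $H\to1$:

\begin{introC}
For every $H\in[0,1)$, the map $Z_H:\AFS\to\CPS$ is an open embedding. For every $R>0$ there is $H(R)<1$, independent of $g$, such that for $H\geqslant H(R)$ the image of $Z_H$ contains all the projective structures whose Schwarzian derivative has supremum norm at most $R$.
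\end{introC}

Quasi-Fuchsian structures satisfy this bound with $R=3/2$, by the Kraus-Nehari inequality. The formula for $\kappa_H$ then comes from a variational formula for $W_H$, which also extends \eqref{loustau} to all of $\QFS$.

\begin{center}
\rule{120pt}{.5pt}
\end{center}

\emph{Note:} Families of flat connections attached to constant mean curvature surfaces are classical (see \cite{Bob91}). Our use of them follows twistor theory \cite{HKLR87}, and the limit $H\to1$ is an analogue of Gaiotto's conformal limit \cite{Gai14}. Surfaces of constant mean curvature close to $1$ were constructed in \cite{MP11,Qui20,CMS22}, in a range of $H$ that depends on the quasi-Fuchsian manifold; here a uniform range is essential. Donaldson's structure has been taken in other directions in \cite{MST21} (anti-de Sitter manifolds) and \cite{EMRST26} (minimal surfaces in $\PSL_2(\C)$). Other invariant structures on $\QFS$ are studied in \cite{LS17}.

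The metrics of Theorem \ref{main} are incomplete. This is unavoidable: $\QFS$ is a bounded domain, and a complete Ricci-flat manifold has no nonconstant bounded harmonic function \cite{Yau75}. We do not determine the best value of $H_*$.

\bigskip

\emph{Structure of the paper:} Section \ref{prelim} sets up notation and recalls known facts. Section \ref{cmc} relates constant mean curvature surfaces to Donaldson's metric. Theorem \ref{image} is proved in section \ref{large} and Theorem \ref{noext} in section \ref{small}. Section \ref{renorm} deals with the renormalized volume and completes the proof of Theorem \ref{main}.

\section{Projective structures and Taubes' moduli space}\label{prelim}

\subsection{Projective structures and symplectic forms}

A holomorphic quadratic differential $q\,dz^2$ pairs with a Beltrami differential $\mu$ by $\int q\mu\,dx\,dy$. This fixes the canonical $1$-form $\xi$ of $T^*\TS$, and $\can=d\xi$. For a harmonic Beltrami differential we put $g_{WP}(\mu,\mu)=\int|\mu|^2da$, where $da$ is the hyperbolic area form, and $\omega_{WP}=g_{WP}(i\,\cdot,\cdot)$.

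Let $\XS$ be the character variety of $\pi_1(S)$ in $\PSL_2(\C)$. Non-elementary representations are smooth points of $\XS$, where the complex dimension is $6g-6$. If two tangent vectors at such a point are given by variations $\dot\Theta_1,\dot\Theta_2$ of a flat connection form, Goldman's form is
\begin{equation}\label{goldman}
\omega_G(\dot\Theta_1,\dot\Theta_2)=\int_S\tr(\dot\Theta_1\wedge\dot\Theta_2)~.
\end{equation}
The holonomy of a projective structure is non-elementary, and the holonomy map $\CPS\to\XS$ is a local biholomorphism. We use it to regard $\omega_G$ as a form on $\CPS$. See \cite{Dum09} for background.

For $Z\in\CPS$, let $\tau(Z)\in T^*_{p(Z)}\TS$ be the Schwarzian derivative of the developing map of $Z$ with respect to the Fuchsian uniformization. We measure it with the hyperbolic metric and put
\[
\mathcal{CP}_R(S)=\{Z\in\CPS:\ \|\tau(Z)\|_\infty\leqslant R\}~.
\]
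This set is connected, since $\tau:\CPS\to T^*\TS$ is a diffeomorphism.

\begin{theorem}[Kraus, Nehari \cite{Neh49}]\label{nehari}
Let $f$ be a locally injective meromorphic function on the hyperbolic plane, with Schwarzian derivative $\mathcal Sf$. If $f$ is injective, then $\|\mathcal Sf\|_\infty\leqslant3/2$. If $\|\mathcal Sf\|_\infty\leqslant1/2$, then $f$ is injective.
\end{theorem}

By Bers' simultaneous uniformization, $\QFS\subset\XS$ is parametrized by pairs $(X,Y)\in\TS\times\mathcal T(\overline S)$; we write $Q(X,Y)$ for the corresponding representation. In particular $\QFS$ is simply connected. Taking the projective structure of the upper ideal boundary embeds $\QFS$ as an open subset of $\CPS$, which is contained in $\mathcal{CP}_{3/2}(S)$.

\subsection{Minimal hyperbolic germs}

A \emph{minimal hyperbolic germ} is a pair $(\I,q)$, where $\I$ is a Riemannian metric on $S$ and $q$ is a holomorphic quadratic differential for its conformal class, such that the curvature of $\I$ is
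\begin{equation}\label{gauss}
K=-1-\lambda^2,\qquad\text{where }\lambda=|q|/\I~.
\end{equation}
Equivalently, $\I$ and $\II=\re q$ are the fundamental forms of an equivariant minimal immersion $\tilde S\to\HH^3$, with principal curvatures $\pm\lambda$.\footnote{Our convention is $\II=-\I(\nabla\nu,\cdot)$, where $\nu$ is the unit normal.} Germs up to isotopy form a smooth manifold $\cH$ of dimension $12g-12$, whose tangent vectors are represented by the solutions of the linearized equations \cite{Tau04}. We put $\Psi(\I,q)=([\I],q)$.

The Jacobi operator of a germ is $\Delta_{\I}-2(1-\lambda^2)$. The germ is \emph{stable} if this operator is nonpositive, and \emph{strictly stable} if it is negative. The same operator is obtained by linearizing \eqref{gauss} under a conformal change of $\I$, with $q$ fixed. Hence $\ker d\Psi$ is the kernel of the Jacobi operator, and $\Psi$ is a local diffeomorphism at strictly stable germs.

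The almost-Fuchsian space $\AFS\subset\cH$ is defined by $\max\lambda<1$, and $\FS$ by $q=0$. Almost-Fuchsian germs are strictly stable. By \cite{Uhl83}, they have quasi-Fuchsian holonomy and $\AFS$ is connected. We write $\Hs$ for the component of the set of strictly stable germs that contains $\AFS$.

\begin{lemma}\label{compact}
If a germ satisfies $\lambda\leqslant C$, then $(1+C^2)^{-1}h\leqslant\I\leqslant h$, where $h$ is the hyperbolic metric conformal to $\I$. The germs that satisfy $\lambda\leqslant C$ and whose conformal class lies in a given compact subset of $\TS$ form a compact subset of $\cH$.
\end{lemma}

\begin{proof}
Write $\I=e^{2u}h$. Then $\Delta_hu=(1+\lambda^2)e^{2u}-1$, and the maximum principle gives the first claim. It follows that $u$, $\Delta_hu$ and $q$ are bounded, so the second claim follows from elliptic estimates.
\end{proof}

\section{Constant mean curvature surfaces and Donaldson's metric}\label{cmc}

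Throughout the paper, the parameters $H\in(-1,1)$, $s\in\R$ and $t>0$ are related by
\[
H=\tanh s,\qquad t=e^{-s}~.
\]

\subsection{A family of flat connections}\label{frames}

\subsubsection*{Frames}

Let $\alpha,\beta$ be complex $1$-forms and $\varpi$ a real $1$-form, defined locally on $S$ up to the changes $(\alpha,\beta,\varpi)\mapsto(e^{i\chi}\alpha,e^{-i\chi}\beta,\varpi-d\chi)$. They define a $\PSL_2(\C)$-connection
\[
\Theta=\frac12\begin{pmatrix}i\varpi&\alpha\\ \beta&-i\varpi\end{pmatrix},
\]
which is flat if and only if
\begin{equation}\label{flat}
d\alpha=-i\varpi\wedge\alpha,\qquad d\beta=i\varpi\wedge\beta,\qquad 2i\,d\varpi=-\alpha\wedge\beta~.
\end{equation}
In that case, let $F$ solve $F^{-1}dF=\Theta$. The second column of $F$ defines an equivariant map $D=F_{12}/F_{22}:\tilde S\to\C\mathbf P^1$, and $dD=\alpha/(2F_{22}^2)$. So if $\alpha:TS\to\C$ is everywhere an orientation-preserving isomorphism, $D$ is the developing map of a projective structure, for which the metric $|\alpha|^2$ is conformal.

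Identify $\HH^3$ with the set of positive Hermitian matrices of determinant $1$. For $r\in\R$, put
\[
F_r=F\diag(e^{-r/2},e^{r/2}),\qquad f_r=F_rF_r^*:\tilde S\to\HH^3~.
\]
The maps $f_r$ are equivariant; they are the Epstein surfaces of $|\alpha|^2$ \cite{Eps84}. The curves $r\mapsto f_r(x)$ are unit speed geodesics, normal to these surfaces and converging to $D(x)$. The Hermitian and anti-Hermitian parts of $F_r^{-1}dF_r$ are
\begin{equation}\label{parts}
\frac12\begin{pmatrix}0&\vartheta_r\\ \bar\vartheta_r&0\end{pmatrix}\quad\text{and}\quad
\frac12\begin{pmatrix}i\varpi&\vartheta'_r\\ -\bar\vartheta'_r&-i\varpi\end{pmatrix},
\qquad\text{where }\vartheta_r=\frac{e^r\alpha+e^{-r}\bar\beta}{2}
\end{equation}
and $\vartheta'_r=\partial_r\vartheta_r$. The fundamental forms of $f_r$, for the normal $\nu=\partial_r$, are therefore $|\vartheta_r|^2$ and $-\frac12\partial_r|\vartheta_r|^2$.

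Given a metric $\I=e^{2u}|dz|^2$ and a holomorphic quadratic differential $q\,dz^2$, put
\[
\theta=e^udz,\qquad\psi=qe^{-u}dz,\qquad i\varpi=\partial u-\bar\partial u~.
\]
Then $d\theta=-i\varpi\wedge\theta$, $d\psi=i\varpi\wedge\psi$, $\theta\wedge\psi=0$ and $2i\,d\varpi=K\,\theta\wedge\bar\theta$. We use these forms in two ways.

\subsubsection*{The connection of a projective structure}

If $\I$ is hyperbolic, then
\begin{equation}\label{oper}
\alpha=\theta,\qquad\beta=\bar\theta+\psi
\end{equation}
solve \eqref{flat}. The function $y=e^{-u/2}F_{22}$ is proportional to $(D_z)^{-1/2}$, and it satisfies $y_{zz}=(u_z^2-u_{zz}+q/4)\,y$. So $\mathcal SD=2(u_{zz}-u_z^2)-q/2$. Since $q=0$ gives the Fuchsian structure, \eqref{oper} describes the projective structure with $\tau=-q/2$.

\subsubsection*{The connections of a minimal germ}

If $(\I,q)$ is a minimal hyperbolic germ, put
\begin{equation}\label{family}
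\alpha=\theta-t\,\bar\psi,\qquad\beta=\bar\theta+t^{-1}\psi~.
\end{equation}
Then $\alpha\wedge\beta=(1+\lambda^2)\,\theta\wedge\bar\theta$, so \eqref{flat} holds for every $t$. Taking holonomy gives a map $\hol_H:\cH\to\XS$.

Here $\vartheta_r=\cosh r\,\theta-\sinh(r-s)\,\bar\psi$. For the surface $\Sigma_H=f_s$, this gives
\begin{equation}\label{cmcframe}
\vartheta_s=\cosh s\,\theta,\qquad\vartheta'_s=\sinh s\,\theta-\bar\psi~,
\end{equation}
so its fundamental forms are
\begin{equation}\label{lawson}
\I_H=\cosh^2\!s\;\I,\qquad\II_H=-H\,\I_H+\cosh s\,\re q~.
\end{equation}
Thus $\Sigma_H$ is immersed, with constant mean curvature $H$ with respect to $-\nu$. Its Jacobi operator is $1-H^2$ times that of the germ. Formula \eqref{lawson} is Lawson's bijection between minimal germs and the solutions of the Gauss-Codazzi equations with constant mean curvature $H$. In particular $\hol_0$ is the usual holonomy of a germ. We write
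\[
\Psi_H(\I,q)=([\I],\cosh s\;q)\in T^*\TS
\]
for the conformal class and the Hopf differential of $\Sigma_H$.

If $t\max\lambda<1$, then $\alpha$ is an orientation-preserving isomorphism, so $D$ defines a projective structure $Z_H(\I,q)$ with holonomy $\hol_H(\I,q)$. For $H\in[0,1)$ we obtain a smooth map
\[
Z_H:\AFS\to\CPS~.
\]
It commutes with the mapping class group and is the identity on $\FS$.

\subsection{Pulling back Goldman's form}

Let $\Omega=\Psi^*\can$.

\begin{propo}\label{pullback}
There is a closed real $2$-form $\omega_0$ on $\cH$, which restricts to $\omega_{WP}$ on $\FS$, such that wherever $\hol_H$ is non-elementary,
\begin{equation}\label{twistor}
\hol_H^*\omega_G=\omega_0-\frac i2\left(t^{-1}\Omega+t\,\overline\Omega\right)~.
\end{equation}
\end{propo}

\begin{proof}
A variation $\dot\theta=a\theta+\mu\bar\theta$ changes the conformal class by the Beltrami differential $\mu$. Since $\theta\wedge\psi=0$ along any family, we have
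\begin{equation}\label{liouville}
\int_S\theta\wedge\dot\psi=\int_S\psi\wedge\dot\theta=\int_Sq\mu\,dz\wedge d\bar z=-2i\,\Psi^*\xi~.
\end{equation}
The exterior derivative of this identity is $\int_S(\dot\psi_1\wedge\dot\theta_2+\dot\theta_1\wedge\dot\psi_2)=-2i\,\Omega$. By \eqref{goldman},
\[
\hol_H^*\omega_G=\frac14\int_S\left(-2\dot\varpi_1\wedge\dot\varpi_2+\dot\alpha_1\wedge\dot\beta_2+\dot\beta_1\wedge\dot\alpha_2\right)~.
\]
Substituting \eqref{family} gives \eqref{twistor}, with
\begin{equation}\label{omega0}
\omega_0=\frac12\int_S\left(-\dot\varpi_1\wedge\dot\varpi_2+\re\big(\dot\theta_1\wedge\dot{\bar\theta}_2-\dot\psi_1\wedge\dot{\bar\psi}_2\big)\right)~.
\end{equation}
Near any germ, \eqref{twistor} applies for all small $t$, because $Z_H$ is then defined. So $\omega_0$ is closed.

A tangent vector to $\FS$ is represented by a harmonic Beltrami differential $\mu$, with $\dot\theta=\mu\bar\theta$, $\dot\varpi=0$ and $\dot\psi=0$. On such vectors, \eqref{omega0} equals $-\im\int\mu_1\bar\mu_2\,da=\omega_{WP}(\mu_1,\mu_2)$.
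\end{proof}

The same computation, applied to \eqref{oper} with $q=-2\tau$, gives
\begin{equation}\label{kawai}
\omega_G=p^*\omega_{WP}+i\,\tau^*\can\qquad\text{on }\CPS~.
\end{equation}
This is Loustau's version \cite{Lou15a} of a theorem of Kawai \cite{Kaw96}.

\subsection{The hyperkähler structure}

On $\AFS$, the next statement is Donaldson's theorem \cite{Don03,Hod05,Tra18}. We need it on $\Hs$ and with our normalizations, so we derive it from \eqref{twistor} by the usual twistor argument.

\begin{theorem}\label{donaldson}
The forms $(\omega_0,\re\Omega,\im\Omega)$ are the Kähler forms of a hyperkähler structure $(\bg,\bI,\bJ,\bK)$ on $\Hs$. The circle action $q\mapsto e^{i\chi}q$ is isometric, and $\bg$ restricts to $g_{WP}$ on its fixed set $\FS$.
\end{theorem}

\begin{proof}
Let $\bI$ be the pullback by $\Psi$ of the complex structure of $T^*\TS$, and let $V^{1,0}\oplus V^{0,1}$ be the corresponding splitting of a complexified tangent space. For small $t>0$, consider the complex bilinear form
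\[
\Omega+2it\,\omega_0+t^2\,\overline\Omega=2it\,\hol_H^*\omega_G~.
\]
Its rank is at most $6g-6$, because it factors through the holomorphic tangent space of $\XS$. It is nondegenerate on $V^{1,0}$, which has dimension $6g-6$. So its kernel is the orthogonal of $V^{1,0}$. This is a graph $\{v+tLv+O(t^2):v\in V^{0,1}\}$ depending analytically on $t$, where $L:V^{0,1}\to V^{1,0}$ is linear.

At order $t$, the equation of the kernel reads
\begin{equation}\label{order1}
\Omega(Lv,\cdot)+2i\,\omega_0(v,\cdot)=0~.
\end{equation}
Hence the real form $\omega_0$ has type $(1,1)$. At order $t^2$, the $(0,1)$-part of the equation reads
\begin{equation}\label{order2}
2i\,\omega_0(Lv,\cdot)+\overline\Omega(v,\cdot)=0~.
\end{equation}
Hence $\omega_0$ is nondegenerate.

The real endomorphism $\bJ=L\oplus\overline L$ anticommutes with $\bI$. By \eqref{order2} and its conjugate, $\omega_0(\bJ\cdot,\cdot)=\im\Omega$. Together with \eqref{order1}, this gives $\bJ^2=-1$. Put $\bK=\bI\bJ$ and $\bg=\omega_0(\cdot,\bI\cdot)$. Then $\bg$ is symmetric and nondegenerate, and
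\[
\omega_0=\bg(\bI\cdot,\cdot),\qquad\im\Omega=\bg(\bK\cdot,\cdot),\qquad\re\Omega=\im\Omega(\bI\cdot,\cdot)=\bg(\bJ\cdot,\cdot)~.
\]

On $T\FS$ we have $\bg=g_{WP}$ and $\Omega=0$. So $T\FS$ and $\bJ\,T\FS$ are orthogonal and positive definite, and $\bg$ is positive definite along $\FS$. As $\Hs$ is connected, $\bg$ is positive definite everywhere. The three forms are closed, so the structure is hyperkähler \cite[Lemma 6.8]{Hit87}. Finally, the circle action preserves $\bI$ and the form \eqref{omega0}.
\end{proof}

We now rescale and rotate this structure. Put
\begin{equation}\label{rotate}
\bg_H=\cosh s\;\bg,\qquad\bJ_1=\frac{\sinh s\,\bI-\bK}{\cosh s},\qquad\bJ_2=\frac{\bI+\sinh s\,\bK}{\cosh s},\qquad\bJ_3=-\bJ~.
\end{equation}
Then $\bJ_1\bJ_2=\bJ_3$, and \eqref{rotate} is again a hyperkähler structure. Its first Kähler form is
\[
\kappa_H=\sinh s\,\omega_0-\im\Omega~.
\]

\begin{coro}\label{compatible}
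On the open subset of $\Hs$ where $\hol_H$ is non-elementary, the Kähler forms of \eqref{rotate} are $(\kappa_H,\re\hol_H^*\omega_G,\im\hol_H^*\omega_G)$, and $\hol_H$ is a local biholomorphism for $\bJ_1$. Moreover,
\begin{equation}\label{kappa}
\kappa_H=\cosh s\,\big(H\re\hol_H^*\omega_G-\im\Psi_H^*\can\big)~.
\end{equation}
\end{coro}

\begin{proof}
Equation \eqref{twistor} can be written
\[
\hol_H^*\omega_G=(\omega_0+\sinh s\,\im\Omega)-i\cosh s\,\re\Omega~.
\]
This gives the Kähler forms and \eqref{kappa}. In particular $\hol_H^*\omega_G$ is a complex symplectic form for $\bJ_1$, so $\hol_H$ is a local diffeomorphism. It is holomorphic because the kernel of a complex symplectic form in the complexified tangent space is the space of $(0,1)$-vectors.
\end{proof}

Since $\hol_H$ is the identity on $\FS$, we may regard \eqref{rotate} as a compatible hyperkähler structure on a neighborhood of $\FS$ in $\QFS$. For $H=0$ it is Donaldson's. The next two sections study how far it extends.

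\section{Large mean curvature}\label{large}

In this section $H\in[0,1)$, so that $t\in(0,1]$.

\subsection{Injectivity}

\begin{propo}\label{injective}
The map $Z_H:\AFS\to\CPS$ is injective.
\end{propo}

\begin{proof}
For an almost-Fuchsian germ, let $r_-\leqslant r_+$ be the eigenvalues of the quadratic form $\re(\alpha\beta)$ with respect to $|\alpha|^2$. At a given point we may arrange that $\psi=\lambda\theta$. Then \eqref{family} gives
\begin{equation}\label{eigen}
r_\pm=\frac{1\pm\lambda/t}{1\mp t\lambda},\qquad1+t^2r_\pm=\frac{1+t^2}{1\mp t\lambda}>0,\qquad\sum_\pm\frac1{1+t^2r_\pm}=\frac2{1+t^2}~.
\end{equation}
The function $k(x)=\sum_\pm(1+xt^2r_\pm)^{-1}$ is convex on $[0,1]$, and
\[
k'(1)=-\frac{t^2}{(1+t^2)^2}\sum_\pm(1\pm\lambda/t)(1\mp t\lambda)=-\frac{2t^2(1-\lambda^2)}{(1+t^2)^2}<0~.
\]
Therefore
\begin{equation}\label{convex}
k(x)>\frac2{1+t^2}\qquad\text{for }0<x<1~.
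\end{equation}

Suppose that a second almost-Fuchsian germ, whose data we mark with hats, has the same image under $Z_H$. After an isotopy and a conjugation, the two developing maps coincide. After rotating $\hat\theta$, the frames are then related by
\[
\hat F=F\begin{pmatrix}1&0\\c&1\end{pmatrix}\diag(e^{-\phi/2},e^{\phi/2})~,
\]
with $\phi$ real. This gives
\[
\hat\alpha=e^\phi\alpha,\qquad i\hat\varpi=i\varpi+c\alpha-d\phi,\qquad\hat\beta=e^{-\phi}(\beta+2\,dc-2ic\varpi-c^2\alpha)~.
\]
The first equation shows that $\phi$ is a globally defined function on $S$. The second shows that $d\phi=\re(c\alpha)$.

At a maximum point of $\phi$ we have $c=0$, so
\[
\re(\hat\alpha\hat\beta)=\re(\alpha\beta)+2\operatorname{Hess}\phi\leqslant\re(\alpha\beta)~.
\]
Hence $\hat r_\pm\leqslant e^{-2\phi}r_\pm$ at this point. By \eqref{eigen} for the second germ,
\[
\frac2{1+t^2}=\sum_\pm\frac1{1+t^2\hat r_\pm}\geqslant k(e^{-2\phi})~.
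\]
In view of \eqref{convex}, $\max\phi\leqslant0$. Exchanging the two germs, we get $\phi=0$, and then $c=0$. So $\hat\alpha=\alpha$ and $\hat\beta=\beta$. These forms determine $\theta$ and $\psi$ by \eqref{family}, so the germs coincide.
\end{proof}

\subsection{A curvature estimate}

\begin{propo}\label{estimate}
For every $R>0$ there is $H(R)<1$, independent of $g$, with the following property. If $H\geqslant H(R)$, and if $(\I,q)\in\AFS$ satisfies $Z_H(\I,q)\in\mathcal{CP}_R(S)$, then $\max\lambda\leqslant1/2$.
\end{propo}

\begin{proof}
We first show that if $t\leqslant1/2$ and $Z_H(\I,q)\in\mathcal{CP}_R(S)$, then $D$ is injective on the $\I$-balls of $\tilde S$ of some radius $\delta>0$ that depends only on $R$.

The metrics $|\alpha|^2$ and $\I$ have the same connection form $\varpi$, and the ratio of their area forms is $1-t^2\lambda^2$. So $|\alpha|^2$ has curvature $-(1+\lambda^2)/(1-t^2\lambda^2)\geqslant-3$. By the maximum principle, the hyperbolic metric $h_Z$ of the projective structure satisfies
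\[
h_Z\leqslant3|\alpha|^2\leqslant12\,\I~.
\]
On an $h_Z$-ball of radius $r$, the norm of $\mathcal SD$ with respect to the complete hyperbolic metric of that ball is at most $R\tanh^2(r/2)$. The claim now follows from Theorem \ref{nehari}.

Suppose that the proposition fails. Then there are $t_n\to0$ and almost-Fuchsian germs $(\I_n,q_n)$, on surfaces of any genus, whose developing maps $D_n$ are injective on balls of radius $\delta$, and such that $\lambda_n>1/2$ at some point. Identify each universal cover conformally, for $\I_n$, with the unit disk, so that this point is $z=0$. Write $\I_n=e^{2u_n}|dz|^2$.

By Lemma \ref{compact} and \eqref{gauss}, the functions $u_n$, $q_n$ and $\Delta u_n$ are locally uniformly bounded. So $u_n$ and $q_n$ are bounded in $C^1$ near $0$. Along a subsequence,
\[
e^{u_n(0)}\to a>0,\qquad q_n(0)e^{-u_n(0)}\to b\neq0~.
\]
Substitute $z=\sqrt{t_n}\,w$. By \eqref{family}, locally uniformly in $w\in\C$,
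\[
t_n^{-1/2}\alpha_n\to a\,dw,\qquad t_n^{1/2}\beta_n\to b\,dw,\qquad\varpi_n\to0~.
\]
This rescaling of $\alpha_n$ and $\beta_n$ is a constant diagonal gauge transformation, so it does not change the developing map. Normalize the new frames to be the identity at $w=0$. They converge locally uniformly to
$\exp\left(\frac w2\left(\begin{smallmatrix}0&a\\b&0\end{smallmatrix}\right)\right)$.
Thus, up to post-composition with Möbius maps,
\[
D_n(\sqrt{t_n}\,w)\longrightarrow\frac{a}{\sqrt{ab}}\tanh\left(\frac{\sqrt{ab}}2\,w\right)~.
\]
The limit is a periodic local homeomorphism from $\C$ to $\C\mathbf P^1$. By the stability of local degree, there is a constant $C$ such that $D_n$ is not injective on $\{|z|\leqslant C\sqrt{t_n}\}$ for large $n$. The $\I_n$-diameter of this disk tends to $0$, which is a contradiction.
\end{proof}

\subsection{The image of almost-Fuchsian space}

\begin{theorem}\label{image}
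For every $H\in[0,1)$, the map $Z_H:\AFS\to\CPS$ is an open embedding. For every $R>0$ there is $H(R)<1$, independent of $g$, such that for $H\geqslant H(R)$ the image of $Z_H$ contains $\mathcal{CP}_R(S)$.
\end{theorem}

\begin{proof}
The map $Z_H$ is a local diffeomorphism by Corollary \ref{compatible}, and it is injective by Proposition \ref{injective}. So it is an embedding onto an open set $\mathcal U_H$.

Let $H\geqslant H(R)$, with $H(R)$ as in Proposition \ref{estimate}. We show that $\mathcal U_H\cap\mathcal{CP}_R(S)$ is closed. Suppose that a sequence $Z_H(\I_n,q_n)\in\mathcal{CP}_R(S)$ converges to $Z$. Then $\lambda_n\leqslant1/2$. The conformal classes of $\I_n$ and $|\alpha_n|^2$ differ by a Beltrami coefficient of modulus $t\lambda_n\leqslant1/2$, so $[\I_n]$ stays in a compact subset of $\TS$. By Lemma \ref{compact}, a subsequence of the germs converges to a germ with $\lambda\leqslant1/2$. This germ is almost-Fuchsian, and its image is $Z$.

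Thus $\mathcal U_H\cap\mathcal{CP}_R(S)$ is open and closed in the connected set $\mathcal{CP}_R(S)$. It contains $\FS$, so it is all of $\mathcal{CP}_R(S)$.
\end{proof}

\section{Small mean curvature}\label{small}

Call a germ \emph{degenerate} if it is stable but not strictly stable. The kernel of its Jacobi operator is then spanned by a positive function $f$, and $q\neq0$. We show that degenerate germs obstruct the extension of $\kappa_H$, and then that one of them can be reached without leaving $\QFS$.

\subsection{Degenerate germs}

\begin{lemma}\label{kernel}
Let $x$ be a degenerate germ such that $\hol_H(x)$ is non-elementary. There is $v\in T_x\cH$ with $d\hol_H(v)=0$ and $\iota_v(\sinh s\,\omega_0-\im\Omega)\neq0$.
\end{lemma}

\begin{proof}
Move $\Sigma_H$ in the normal direction with speed $f$. The holonomy does not change, and the mean curvature does not change to first order. By \eqref{lawson}, this defines a tangent vector $v\in T_x\cH$ with $d\hol_H(v)=0$.

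Since $\dot\I_H=-2f\,\II_H$, the conformal class moves by $\mu=-f\bar qe^{-2u}/\cosh s$. Therefore
\[
\xi(d\Psi(v))=-\frac1{\cosh s}\int_Sf\lambda^2\,da_{\I}\neq0~,
\]
and $d\Psi(v)\neq0$. The kernel of the nonzero complex linear form $\can(d\Psi(v),\cdot)$ has real codimension $2$. The image of $d\Psi$ has real codimension $1$, because $\ker d\Psi$ is the kernel of the Jacobi operator. Hence $\iota_v\Omega\neq0$.

On the other hand $\iota_v\hol_H^*\omega_G=0$. By \eqref{twistor}, this means that $\iota_v\re\Omega=0$ and $\iota_v\omega_0=-\sinh s\,\iota_v\im\Omega$. It follows that
\[
\iota_v(\sinh s\,\omega_0-\im\Omega)=-\cosh^2\!s\;\iota_v\im\Omega\neq0~.\qedhere
\]
\end{proof}

\subsection{A degenerate germ with quasi-Fuchsian holonomy}

We use Schoen's curvature estimate \cite{Sch83}: the principal curvatures of a complete, two-sided, stable minimal surface immersed in $\HH^3$ are bounded by a universal constant $C_0$. It applies to the universal cover of a stable germ, because the positive first eigenfunction lifts. So $\lambda\leqslant C_0$ for every stable germ.

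The next proof plays this bound against a closed geodesic whose holonomy twists rapidly. The influence of such geodesics on minimal surfaces is studied in \cite{HW19}, and the sequence we use is that of Kerckhoff and Thurston \cite{KT90}.

\begin{propo}\label{path}
There is a continuous path $[0,1]\to\cH$ from a Fuchsian germ to a degenerate germ, along which $\hol_0$ is quasi-Fuchsian, and which lies in $\Hs$ except for its endpoint.
\end{propo}

\begin{proof}
Let $\mathcal W$ be the component of $\Hs\cap\hol_0^{-1}(\QFS)$ that contains $\AFS$. It suffices to show that $\mathcal W$ is not closed in $\hol_0^{-1}(\QFS)$. Indeed, a boundary point $x$ of $\mathcal W$ in this open set is degenerate. Along the tangent vector at $x$ given by $\dot u=f$, the quantity
\[
\int_S\left(|df|^2+2(1-\lambda^2)f^2\right)da_{\I}
\]
has derivative $4\int_S(1+\lambda^2)f^3\,da_{\I}>0$. So the first eigenvalue has nonzero differential at $x$, and the strictly stable germs near $x$ form a half-ball. This gives the path.

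Suppose then that $\mathcal W$ is closed in $\hol_0^{-1}(\QFS)$.

\medskip
\emph{Step 1: $\hol_0:\mathcal W\to\QFS$ is a diffeomorphism.} Fix $X_0\in\TS$, and write $\ell$ for lengths of free homotopy classes. On a compact subset of $\QFS$, the translation lengths satisfy $\ell_\rho\geqslant c\,\ell_{X_0}$ for some $c>0$. If a germ $(\I,q)$ has holonomy $\rho$ in this set, its hyperbolic metric $h$ satisfies
\[
\ell_h\geqslant\ell_{\I}\geqslant\ell_\rho\geqslant c\,\ell_{X_0}~.
\]
This confines $h$ to a compact subset of $\TS$.\footnote{The systole of $h$ is bounded below, so by Mumford's theorem $h$ has a marking of bounded length. This marking has bounded length on $X_0$, which leaves finitely many possibilities.} By Schoen's estimate and Lemma \ref{compact}, $\hol_0:\mathcal W\to\QFS$ is proper. It is a local diffeomorphism by Corollary \ref{compatible}, and $\QFS$ is simply connected. So it is a diffeomorphism.

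\medskip
\emph{Step 2: symmetric manifolds have bounded twisting.} Let $\sigma$ be an orientation-reversing involution of $S$ that fixes pointwise a nonseparating simple closed curve $\gamma$. Choose the base point on $\gamma$. The map $(\I,\II)\mapsto(\sigma^*\I,-\sigma^*\II)$ corresponds to precomposing the minimal immersion with a lift of $\sigma$. It preserves $\mathcal W$ and changes the holonomy $\rho$ into $\rho\circ\sigma_*$.

Let $\rho\in\QFS$ be conjugate to $\rho\circ\sigma_*$. By Step 1, its germ in $\mathcal W$ has an isometry isotopic to $\sigma$ which reverses the sign of $\II$. The lift of this isometry that induces $\sigma_*$ is an anticonformal involution of the disk $\tilde S$ commuting with $\gamma$. Its fixed set is a $\gamma$-invariant geodesic of $\I$, and $\II(e,e)=0$ for its unit tangent vector $e$. The image of this line in $\HH^3$ is therefore a geodesic, namely the axis of $\rho(\gamma)$. Along the axis, the normal $\nu$ rotates with speed $\lambda\leqslant C_0$. So the complex length of $\rho(\gamma)$ has a determination $l+i\eta$ with
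\begin{equation}\label{twist}
|\eta|\leqslant C_0\,l~.
\end{equation}

\medskip
\emph{Step 3: the bound \eqref{twist} fails.} Let $T$ be the Dehn twist along $\gamma$. Then $\sigma T=T^{-1}\sigma$, so the representations
\[
\rho_n=Q(T^nX_0,\,T^{-n}\sigma X_0)
\]
are symmetric as in Step 2. We may assume that $T_*$ fixes the subgroup $\Pi=\pi_1(S\setminus\gamma)$, which contains $\gamma$, and sends a dual loop $\delta$ to $\delta\gamma$.

Each of the two sequences $\rho_n\circ T_*^{\pm n}$ lies in a fixed Bers slice. Hence, after conjugation and extraction, each converges to a discrete faithful representation \cite{Ber70}. The two sequences agree on $\Pi$, where the limits are non-elementary, so the same conjugation works for both. Thus $\rho_n(\delta\gamma^{\pm n})$ are bounded, and so is $\rho_n(\gamma^{2n})$. Moreover, $\rho_n(\gamma)$ converges to an isometry with no fixed point in $\HH^3$.

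Fix $o\in\HH^3$. Let $r$ be its distance to the axis of $\rho_n(\gamma)$, and let $d_j$ be its displacement under $\rho_n(\gamma^j)$. Then
\[
\sinh^2\frac{d_j}2=\cosh^2r\,\sinh^2\frac{jl}2+\sinh^2r\,\sin^2\frac{j\eta}2~.
\]
With \eqref{twist}, this gives
\[
\sinh\frac{d_{2n}}2\geqslant2n\cosh r\,\sinh\frac l2\geqslant\frac{2n}{\sqrt{1+C_0^2}}\,\sinh\frac{d_1}2~.
\]
The left side is bounded, while the right side tends to infinity. This is a contradiction.
\end{proof}

\subsection{Donaldson's structure does not extend}

\begin{theorem}\label{noext}
There is $\varepsilon=\varepsilon(S)>0$ such that for $0\leqslant H<\varepsilon$, no Ricci-flat Kähler form on $\QFS$ agrees with $\kappa_H$ near $\FS$. In particular, Donaldson's structure does not extend to a compatible hyperkähler structure on $\QFS$.
\end{theorem}

\begin{proof}
Since $\QFS$ is open in $\XS$, the map $\hol_H$ sends the path of Proposition \ref{path} into $\QFS$ for all small $H$. Suppose that $\kappa$ is a Ricci-flat Kähler form on $\QFS$ that agrees with $\kappa_H$ near $\FS$.

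Ricci-flat Kähler metrics are real analytic in holomorphic coordinates \cite{DK81}. By Corollary \ref{compatible}, the identity
\[
\hol_H^*\kappa=\sinh s\,\omega_0-\im\Omega
\]
therefore holds on the whole component of $\Hs\cap\hol_H^{-1}(\QFS)$ that contains $\FS$. By continuity, it holds at the degenerate endpoint of the path. There the left side vanishes when contracted with any vector of $\ker d\hol_H$. This contradicts Lemma \ref{kernel}.
\end{proof}

\section{Renormalized volume and the Kähler form}\label{renorm}

Let $H\in[0,1)$. We use $Z_H$ to identify $\AFS$ with the open set $\mathcal U_H\subset\CPS$. By Corollary \ref{compatible}, \eqref{rotate} becomes a compatible hyperkähler structure on $\mathcal U_H$, and $\bJ_1$ is the complex structure of $\CPS$. It remains to compute $\kappa_H$.

\subsection{Definition and variation of the renormalized volume}

A point $Z\in\mathcal U_H$ determines the surface $\Sigma_H$, whose area we denote by $A_H$. It also determines the Epstein surfaces $S_r$ of its hyperbolic metric, which are the maps $f_r$ of the connection \eqref{oper}. All these surfaces are equivariant under the holonomy of $Z$.

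Let $V(r)$ be the signed volume swept out, over a fundamental domain, by an equivariant homotopy from $\Sigma_H$ to $S_r$. It is counted positively in the direction of $\nu$, and it does not depend on the homotopy, by Stokes' theorem. On $S_r$ we have
\begin{equation}\label{epsteinframe}
\vartheta_r=\cosh r\,\theta+\tfrac12e^{-r}\bar\psi,\qquad\vartheta'_r=\sinh r\,\theta-\tfrac12e^{-r}\bar\psi~,
\end{equation}
where $\theta$ and $\psi$ are now those of the hyperbolic metric and of $q=-2\tau(Z)$. So $V'(r)=4\pi(g-1)\cosh^2r-e^{-2r}\|\tau(Z)\|_{L^2}^2$. Hence the limit
\[
W_H=\lim_{r\to\infty}\left(V(r)-4\pi(g-1)\int_0^r\cosh^2x\,dx\right)
\]
exists, locally uniformly on $\mathcal U_H$ together with its derivatives. This is the \emph{renormalized volume} between $\Sigma_H$ and infinity, in the sense of Krasnov and Schlenker \cite{KS08}. For $H=0$ it is the function introduced in \cite{Lou15b}, and the following proposition is then Loustau's variational formula, up to normalization.

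\begin{propo}\label{variation}
On $\mathcal U_H$,
\begin{equation}
dW_H=\re\left[\tau^*\xi+\Psi_H^*\xi\right]-\frac H2\,dA_H~.
\end{equation}
\end{propo}

\begin{proof}
We use the Schläfli formula of Rivin and Schlenker \cite{RS99}, in the form
\begin{equation}\label{schlafli}
\dot V(r)=\frac12\im\int_{S_r}\bar\vartheta\wedge\dot\vartheta'-\frac12\im\int_{\Sigma_H}\bar\vartheta\wedge\dot\vartheta'~.
\end{equation}
Let us check it for signed volumes. The homotopy splits the flat connection on $S\times[0,1]$ into a unitary connection $B$ and a Hermitian part $\Phi$, and the pullback of the volume form is a constant multiple of $\tr\Phi^3$. Flatness gives $d_B\Phi=0$ and $d_B\dot B=-\dot\Phi\wedge\Phi-\Phi\wedge\dot\Phi$. So the variation of $\tr\Phi^3$ is $\frac32\,d\tr(\Phi\wedge\dot B)$. On the boundary, \eqref{parts} gives $\tr(\Phi\wedge\dot B)=\frac i2\im(\bar\vartheta\wedge\dot\vartheta')$. This proves \eqref{schlafli} up to a constant factor. The factor is determined by varying $r$ alone: then $\dot\vartheta'=\vartheta$ on $S_r$, and $\frac12\im(\bar\vartheta\wedge\vartheta)$ is the area form.

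We now evaluate the two terms. Note that $\im\int\bar\theta\wedge\dot\theta$ is the variation of the area of $|\theta|^2$. On $\Sigma_H$, equations \eqref{cmcframe} and \eqref{liouville} give
\[
\frac12\im\int_{\Sigma_H}\bar\vartheta\wedge\dot\vartheta'=\frac H2\,dA_H-\re\Psi_H^*\xi~.
\]
On $S_r$, the area of $|\theta|^2$ is constant, and the computation \eqref{liouville} gives $\int\theta\wedge\dot\psi=\int\psi\wedge\dot\theta=4i\,\tau^*\xi$. By \eqref{epsteinframe},
\[
\frac12\im\int_{S_r}\bar\vartheta\wedge\dot\vartheta'=\re\tau^*\xi+O(e^{-2r})~.
\]
Letting $r\to\infty$ ends the proof.
\end{proof}

Taking the exterior derivative and using \eqref{kawai}, we find $\re\Psi_H^*\can=-\im\omega_G$ on $\mathcal U_H$. For $H\geqslant H(3/2)$, this is a version of \eqref{loustau} that holds on all of $\QFS$.

\subsection{The hyperkähler metric on quasi-Fuchsian space}

\begin{propo}\label{potential}
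Let $E_H=A_H+2H\,W_H$. On $\mathcal U_H$,
\begin{equation}
\kappa_H=\cosh s\,\left(H\,p^*\omega_{WP}-i\partial\bar\partial E_H\right)~.
\end{equation}
\end{propo}

\begin{proof}
Let $\Xi$ be the vector field that generates the circle action, so that $\dot\psi=i\psi$, $\dot\theta=0$ and $\dot\varpi=0$ along $\Xi$. Write $v^\flat=\bg(v,\cdot)$. Since $\iota_\Xi\Omega=i\,\Psi^*\xi$,
\[
(\bK\Xi)^\flat=\re\Psi^*\xi,\qquad(\bJ\Xi)^\flat=-\im\Psi^*\xi~.
\]
By the Gauss-Bonnet formula, the area of $\I$ is $(1-H^2)A_H=4\pi(g-1)-\int\lambda^2da_{\I}$. So \eqref{omega0} gives
\[
(\bI\Xi)^\flat=\iota_\Xi\omega_0=-\frac12\,d\!\int_S\lambda^2da_{\I}=\frac{1-H^2}2\,dA_H~.
\]
Proposition \ref{variation} now yields
\[
\frac12\,dE_H=(\bI\Xi)^\flat+\sinh s\,(\bK\Xi)^\flat+H\re\tau^*\xi=\cosh s\,(\bJ_2\Xi)^\flat+H\re\tau^*\xi~.
\]

Put $d^cE_H=-dE_H\circ\bJ_1$, so that $dd^c=2i\partial\bar\partial$. We have $-v^\flat\circ\bJ_1=(\bJ_1v)^\flat$ and $\bJ_1\bJ_2=-\bJ$. Also $\tau^*\xi$ has type $(1,0)$, because $p$ is holomorphic. Therefore
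\[
\frac12\,d^cE_H=\im\Psi_H^*\xi+H\im\tau^*\xi~.
\]
Taking the exterior derivative and using \eqref{kawai}, we get
\[
i\partial\bar\partial E_H=\im\Psi_H^*\can+H\left(p^*\omega_{WP}-\re\omega_G\right)~.
\]
The result follows by comparing with \eqref{kappa}.
\end{proof}

Take $H_*=H(3/2)$. For $H\geqslant H_*$, Theorems \ref{nehari} and \ref{image} give
\[
\QFS\subset\mathcal{CP}_{3/2}(S)\subset\mathcal U_H~.
\]
So the compatible hyperkähler structure of $\mathcal U_H$ is defined on $\QFS$, and even on a neighborhood of its closure in $\CPS$. It is invariant under the mapping class group, because $\omega_0$ and $\Omega$ are invariant and $Z_H$ is equivariant. By Theorem \ref{donaldson}, $\FS$ is the fixed set of an isometric circle action on $\mathcal U_H$, and $\bg_H$ restricts to $\cosh s\;g_{WP}$ on it. Together with Proposition \ref{potential}, this proves our main result.

\begin{theorem}\label{main}
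There is a constant $H_*<1$, independent of $g$, such that for every $H\in[H_*,1)$ the form
\begin{equation}
\kappa_H=\frac{1}{\sqrt{1-H^2}}\Big(H\,p^*\omega_{WP}-i\partial\bar\partial\big(A_H+2H\,W_H\big)\Big)
\end{equation}
is defined on the whole of $\QFS$, and $(\kappa_H,\re\omega_G,\im\omega_G)$ is a hyperkähler structure invariant under the mapping class group. The Fuchsian locus is totally geodesic, with induced metric $(1-H^2)^{-1/2}g_{WP}$.
\end{theorem}

\end{document}
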